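# The countable fundamental groups of asymptotic cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** A countable group is the fundamental group of an asymptotic cone of a finitely generated group if and only if it is abelian. Moreover, a single finitely presented group realizes all countable abelian groups. In particular, there is a finitely presented group with continuum many pairwise non-homeomorphic asymptotic cones, independently of the Continuum Hypothesis.

## 1. Introduction

Gromov [G] asked how many asymptotic cones a group can have, and what their fundamental groups can be. In particular, he asked whether such a fundamental group is always trivial or of cardinality $\mathfrak c=2^{\aleph_0}$.

For *finitely generated* groups, Thomas and Velickovic [TV] found a group with two non-homeomorphic cones, and Druţu and Sapir [DS] one with continuum many. Every countable group embeds in the fundamental group of some cone (Erschler–Osin [EO]). Ol'shanskii, Osin and Sapir [OOS] realized $\mathbb Z^n$ as the whole fundamental group, and Cornulier and Tessera [CT] realized $\mathbb Z/p$. These constructions use infinitely presented groups. Conner and Kent [CK] and Kent [K] gave criteria for the fundamental group to be uncountable.

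For *finitely presented* groups, Kramer, Shelah, Tent and Thomas [KSTT] showed that some lattices have $2^{\mathfrak c}$ cones if the Continuum Hypothesis (CH) fails. They also showed that under CH a finitely generated group has at most $\mathfrak c$ cones. Without set-theoretic assumptions, Ol'shanskii and Sapir [OS] obtained two non-homeomorphic cones, and Osin and Ould Houcine [OO] obtained countably infinitely many.

Sapir's list [S, §2] contains the following three problems, which to my knowledge have remained open.

1. Is there a finitely presented group with continuum many cones, assuming CH? (Sapir attributes this to Gromov.)
2. Can a cone of a finitely presented group have a nontrivial fundamental group of cardinality less than $\mathfrak c$?
3. Can a cone of a finitely generated group have a countable, or finite, non-abelian fundamental group? (Ol'shanskii–Osin–Sapir.)

We answer all three: yes, yes, and no.

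**Theorem A.** *The fundamental group of an asymptotic cone of a finitely generated group is either countable and abelian, or of cardinality $\mathfrak c$.*

**Theorem B.** *There is a finitely presented group $G$ with the following property. For every countable abelian group $C$ there is a scaling sequence $d$ such that $\pi_1\operatorname{Con}^\omega(G,d)\cong C$ for every non-principal ultrafilter $\omega$.*

"Countable" includes finite. Since there are $\mathfrak c$ countable abelian groups up to isomorphism, the cones of $G$ have at least $\mathfrak c$ homotopy types. Under CH this is the maximum possible.

Theorem A is proved in §3. For Theorem B we follow [OOS] in placing the topology in a central subgroup $Z$. At suitable scales, $Z$ looks like a large power of $C$, with an $\ell^1$ metric, modulo the diagonal. This is a discrete version of the Hartman–Mycielski construction. The difficulty is to make $G$ finitely presented without creating other loops in the cone. We do this by a Higman-type construction whose gluing maps are all isometries and all preserve a family of random normal forms.

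Standard facts on small cancellation and HNN extensions are in [LS], and those on CAT(0) complexes are in [BH].

## 2. Words and loops

Let $G$ be any finitely generated group, and let $X=\operatorname{Con}^\omega(G,(d_i))$ be the ultralimit of $G$ with the word metric divided by $d_i\to\infty$. It is a complete, geodesic, homogeneous space. "Almost all" refers to $\omega$.

A word is *null* if it represents $1$. For a null word $w$, let $A_\delta(w)\le\infty$ be the least $k$ such that $w$ is freely equal to a product of $k$ conjugates of null words of length at most $\delta$. By van Kampen's lemma, the conjugators can be taken of length at most $|w|+k\delta$.

Let $\mathcal F$ be the group of sequences of words $w=(w_i)$ with $|w_i|=O(d_i)$, modulo free equality for almost all $i$. Let $\mathcal R\lhd\mathcal F$ consist of the null sequences, and put
$$\mathcal R_\varepsilon=\{w\in\mathcal R:\ \lim\nolimits_\omega A_{\varepsilon d_i}(w_i)<\infty\}.$$
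Each sequence $w$ defines a Lipschitz path $\bar w$ in $X$. This path lifts to the cone of the free group, which is an $\mathbb R$-tree. So freely equal sequences give paths that are homotopic, relative to endpoints, within the union of their images. We obtain a homomorphism $\iota:\mathcal R\to\pi_1X$.

**Lemma 2.1.** *If all loops of diameter at most $\varepsilon$ in $X$ are null-homotopic, then $\iota$ induces an isomorphism $\mathcal R/\mathcal R_\varepsilon\cong\pi_1X$.*

*Proof.* Clearly $\iota$ kills $\mathcal R_\varepsilon$. Cut a based loop into arcs of diameter less than $\varepsilon/10$. Represent the division points by sequences in $G$ and join consecutive ones by geodesic words. This gives an element of $\mathcal R$. Cutting a homotopy into small squares shows that its class modulo $\mathcal R_\varepsilon$ depends only on the homotopy class of the loop. This map is inverse to the one induced by $\iota$. ∎

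The next lemma is a local form of Papasoglu's argument [P]; compare [CK].

**Lemma 2.2.** *Suppose there are $\varepsilon,K>0$ such that, whenever $0<r\le\varepsilon$ and $w\in\mathcal R$ has $|w_i|\le rd_i$, we have $A_{rd_i/2}(w_i)\le K$ for almost all $i$. Then all loops of diameter at most $\varepsilon/10$ are null-homotopic.*

*Proof.* For such $w$, the loop $\bar w$ extends to a map of a disc with at most $K$ round holes, each of at most half the diameter of the disc. The image has diameter $O(r)$. The boundaries of the holes map to translates of loops $\bar u$ with $|u_i|\le rd_i/2$. Repeat in every hole. By completeness, we get in the limit a continuous disc of diameter $O(r)$.

For an arbitrary loop of diameter at most $\varepsilon/10$, choose nested subdivisions of the circle, with mesh tending to zero, whose arcs at level $k$ have images of diameter at most $2^{-k}\varepsilon/10$. Their chords cut the open disc into polygons. Triangulate these polygons, map the edges to limits of geodesics, and fill the triangles as above. The fillings at level $k$ have diameter $O(2^{-k})$, so the map extends continuously to the given loop. ∎

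## 3. Proof of Theorem A

There are at most $\mathfrak c$ loops in $X$. Assume that $|\pi_1X|<\mathfrak c$.

**Step 1: small loops are null-homotopic.** We adapt Pawlikowski's proof [Pa] of Shelah's theorem on Peano continua. If the assertion fails, homogeneity gives essential loops $\gamma_n$ at the base point, of diameter at most $2^{-n}$. For $x\in\{0,1\}^{\mathbb N}$, let $\gamma_x$ run through $\gamma_n$ on $[2^{-n-1},2^{-n}]$ if $x_n=1$, and be constant elsewhere. Write $x\sim y$ if $\gamma_x$ and $\gamma_y$ are homotopic as based loops. Sequences that differ in exactly one coordinate are inequivalent.

Consider the triples $(x,y,\mu)$, with $\mu\in\mathbb N^{\mathbb N}$, for which there is a based homotopy $H$ from $\gamma_x$ to $\gamma_y$ such that
$$|s-s'|<1/\mu(k)\ \Longrightarrow\ d(H(s),H(s'))\le 1/k\qquad(k\ge1).$$
This set of triples is closed. Indeed, at a limit triple, the requirements on the values of $H$ at rational points form a countable system of distance inequalities. Every finite subsystem has arbitrarily good approximate solutions. By countable saturation of ultraproducts the system has a solution, and by completeness the solution extends to the square.

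Thus $\sim$ is analytic, and so has the Baire property. If it were non-meagre, the Kuratowski–Ulam theorem would give a class that is comeagre in a cylinder. Flipping a free coordinate of that cylinder would give equivalent sequences differing in one coordinate. So $\sim$ is meagre. By Mycielski's theorem, a meagre equivalence relation on the Cantor set has $\mathfrak c$ classes. This is a contradiction.

By Lemma 2.1, $\pi_1X\cong\mathcal R/\mathcal R_\varepsilon$ for some $\varepsilon$. Put $D_i(u,v)=A_{\varepsilon d_i}(uv^{-1})$. This is a conjugation-invariant distance on null words, possibly infinite. Two sequences have the same class exactly when $\lim_\omega D_i<\infty$.

**Step 2: for each $r$, null sequences with $|w_i|\le rd_i$ represent finitely many classes.** Let $k_i$ be the largest $k$ for which there are $k$ null words of length at most $rd_i$ at pairwise $D_i$-distance at least $k$. Fix a list of such words. If there are infinitely many classes, then $\lim_\omega k_i=\infty$. For $t\in(0,1]$, choose word number $\lceil tk_i\rceil$ from the $i$th list. This gives $\mathfrak c$ different classes, a contradiction.

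In particular, $\pi_1X$ is countable.

**Step 3: commutativity.** Fix $v\in\mathcal R$. Conjugate it by all $g\in\mathcal F$ with $\lim_\omega|g_i|/d_i=0$. By Step 2 this gives finitely many classes, represented by $v=v^1,\dots,v^m$.

There is $K\ge2$ such that the following holds for almost all $i$:

> For every word $g$ with $|g|\le d_i/K$ and every $a$, there is $b$ with $D_i(gv_i^ag^{-1},v_i^b)\le K$.

Otherwise, choose for almost every $i$ a counterexample $g_i$ for the largest possible $K\le i$. Then $\lim_\omega|g_i|/d_i=0$, and $(g_i)$ conjugates some $v^a$ outside the $m$ classes, which is impossible.

For almost all $i$, the words $v_i^a$ are at pairwise distance greater than $3K$. Then $b$ is unique; denote it by $\pi_i(g)a$. The triangle inequality gives $\pi_i(gh)=\pi_i(g)\pi_i(h)$ whenever $g,h,gh$ have length at most $d_i/K$. So $\pi_i$ is the restriction of a homomorphism from the free group to $\operatorname{Sym}(m)$. There are only finitely many such homomorphisms, so one of them, $\pi$, occurs for almost all $i$.

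If $g$ is a fixed null word, then $D_i(gv_i^ag^{-1},v_i^a)\le2$ for almost all $i$. Hence $\pi(g)=1$. Therefore $\pi$ factors through $G$.

Every $u\in\mathcal F$ is a finite product of sequences of length at most $d_i/K$. So conjugation by $u$ permutes the $m$ classes by $\lim_\omega\pi(u_i)$. For $u\in\mathcal R$ this permutation is trivial. Thus the class of $v$ is central. ∎

## 4. Random normal forms

Let $F$ be free on $a_1,\dots,a_{100}$, with indices modulo $100$. Put
$$\rho_n=a_1^na_2^n\cdots a_{100}^n,\qquad \sigma_\alpha:F\to F,\quad \sigma_\alpha(a_j)=a_j^\alpha\qquad(n,\alpha\ge1).$$
We call $n$ the *size* of $\rho_n$. For a set $S$ of positive integers, let $R_S$ be the normal closure of $\{\rho_n:n\in S\}$. Let $Q_S=F/R_S$, with word length $|\cdot|_S$. These are Leary's generalized Bestvina–Brady groups of a polygon [L].

The presentation satisfies $C'(3/100)$ and has no proper powers. We use two standard consequences.

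- (Greendlinger) A nonempty reduced null word contains more than $0.91$ of a cyclic shift of a relator or its inverse.
- (Asphericity) $R_S/[F,R_S]$ is free abelian on the $\rho_n$, $n\in S$.

### 4.1. Subgroups that test residues

For $0\le r<m$, take $100$ directed cycles of length $m$. The $j$th has edges labelled $a_j$ and vertices $(j,x)$, $x\in\mathbb Z/m$. Identify $(j,r)$ with $(j+1,0)$. The resulting folded graph $\Sigma$, based at $(1,0)$, defines a finitely generated subgroup $E_{m,r}\le F$. We have $E_{1,0}=F$ and $\sigma_\alpha E_{m,r}=E_{\alpha m,\alpha r}$. Also $\rho_n\in E_{m,r}$ when $n\equiv r\pmod m$.

A subword of length at least $3n$ of a cyclic shift of $\rho_n$ contains some $a_{j-1}a_j^na_{j+1}$. Consequently:

$(*)$ *If such a subword labels a path in $\Sigma$, then $n\equiv r\pmod m$, and the path runs along the based loop labelled $\rho_n$.*

**Lemma 4.1.** *A geodesic word of $Q_S$ that represents an element of the image of $E_{m,r}$ belongs to $E_{m,r}$.*

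*Proof.* Let $u$ be the word. Consider labels $w$ of based loops in $\Sigma$ that equal $u$ in $Q_S$, together with decompositions $w=w'y$, $u=u'y$. Minimize $|w'|+|u'|$. Then $w'u'^{-1}$ is reduced and null.

If it is nonempty, it contains more than $0.91$ of a relator. At most half of that relator lies in the geodesic $u'^{-1}$, so more than $0.41$ of it lies in $w'$. By $(*)$ we can replace this part of $w'$, inside $\Sigma$, by the complementary part of the relator. After enlarging $y$ if necessary, this decreases $|w'|+|u'|$. Hence $w'$ and $u'$ are empty. ∎

### 4.2. A CAT(0) complex

We use the upper half of Leary's branched cover, described directly.

Let $T$ be the Cayley tree of $F$. Attach a Euclidean half-plane along each line $g\langle a_j\rangle$. From each vertex on its boundary draw two rays at angle $\pi/4$ to the boundary, one leaning forward and one backward. Identify the forward ray at $g$ over $g\langle a_j\rangle$ with the backward ray at $g$ over $g\langle a_{j-1}\rangle$, and call it the ray $(g,j)$. The result is a complex $Y$ of squares and half-squares, with an action of $F$.

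Call the vertices outside $T$ *apexes*. An apex $v$ of *size* $n$ lies at height $n/2$. It corresponds to a line in $T$ labelled $\cdots\rho_n\rho_n\cdots$, its *axis*. Let $c_j$, $j\in\mathbb Z$, be the corners of the axis, with $c_{j+1}=c_ja_j^n$. All the rays $(c_j,j)$ pass through $v$. The link of $v$ has vertices $(j,\pm)$, the two directions along these rays. Each $(j,\pm)$ is joined to each $(j+1,\pm)$ by an edge of length $\pi/2$.

The link of a vertex of $T$ is a circle of length $50\pi$ with segments attached. So all links have girth at least $2\pi$. The downward link of each apex is a line. Attaching the apexes in order of height therefore shows that $Y$ is homotopy equivalent to $T$. Thus $Y$ is CAT(0).

Map the link of $v$ linearly to $\mathbb R$ by $(j,\pm)\mapsto j$. For $x\ne v$, let $\varphi_v(x)$ be the coordinate of the direction from $v$ to $x$. The function $\varphi_v$ is well defined up to adding a multiple of $100$. The stabilizer of $v$ is generated by a conjugate $g_v$ of $\rho_n$, which adds $100$ to $\varphi_v$. Two facts will be used repeatedly.

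- If $|\varphi_v(x)-\varphi_v(y)|\ge2$, the angle at $v$ is $\pi$, so $v\in[x,y]$.
- Since $d(v,T)\ge n/2$, the function $\varphi_v$ is $(2/n)$-Lipschitz along $T$.

**Lemma 4.2.** *Parametrize the axis of $v$ linearly so that $c_j$ has coordinate $j$. If $x$ is a vertex of $T$ and $p$ is its projection in $T$ to the axis, then the coordinate of $p$ differs from $\varphi_v(x)$ by at most $1$.*

*Proof.* Complete each half-square to a square by gluing on a triangle. This embeds $Y$ convexly in a CAT(0) square complex. The geodesic $[v,x]$ starts in the interior of an edge or a square. Let $e$ be an edge of that cell at $v$, lying on the ray $(c_j,j)$. It suffices to show that $p\in[c_{j-1},c_{j+1}]$ in $T$.

The hyperplane dual to $e$ separates $v$ from $x$. It crosses only rays $(g,j)$ with $g\in c_j\langle a_{j-1},a_j\rangle$. So it meets only half-planes whose boundaries lie in the subtree $T'$ spanned by this coset. Join $v$ to $p$ within a half-plane, and then $p$ to $x$ within $T$. The hyperplane meets this path, so $T'$ contains a point that projects to $p$. But $T'$ projects onto $[c_{j-1},c_{j+1}]$. ∎

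Call an apex whose size is in $S$ an *$S$-apex*. By Greendlinger's lemma, $\rho_n$ has infinite order in $Q_S$ for $n\notin S$. So $R_S$ acts freely on $Y$ away from the $S$-apexes. In $Y_S=Y/R_S$, the link of an $S$-apex is divided by $\langle g_v\rangle$, and the other links are unchanged. Also $Y_S$ is simply connected, because $R_S$ is generated by elements with fixed points. Hence $Y_S$ is CAT(0).

### 4.3. The normal forms

Choose $\theta=(\theta_1,\theta_2)$ uniformly at random in $[0,100]\times[20,30]$. Call $(s,t)\in\mathbb R^2$ *admissible* if either

- $|s-t|\le\theta_2$, or
- $\theta_2<|s-t|<100-\theta_2$, and $s,t$ lie in the same interval $[\theta_1+100k,\theta_1+100k+100)$.

Admissibility is symmetric and invariant under simultaneous translation by $100$. It holds if $|s-t|\le20$, and it implies $|s-t|\le80$. For all $s,t$, exactly one pair $(s,t+100j)$ is admissible.

An $S$-apex $v\neq x,y$ is *bad* for $(x,y)$ if $(\varphi_v(x),\varphi_v(y))$ is not admissible. A bad apex lies on $[x,y]$. A pair with no bad apex is *normal*.

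**Proposition 4.3.** *Every $q\in Q_S$ has a unique representative $s(q)=s_S^\theta(q)\in F$ such that $(1,s(q))$ is normal. We have $s(q^{-1})=s(q)^{-1}$, and $s(a)=a$ for every letter $a=a_j^{\pm1}$. Moreover:*

**(N1)** *Given $q$ and a letter $a$, there is $n$, independent of $\theta$, such that $s(qa)\ne s(q)a$ with probability at most $2/n$. When this happens, we speak of a* move of size $n$. *In that case $n\in S$ and $n\le|q|_S$. The reduced forms of $s(q)a$ and $s(qa)$ are then $uwu'$ and $uw'u'$, where $w^{-1}w'$ is a cyclic shift of $\rho_n^{\pm1}$ and $|w|\ge3n$.*

**(N2)** *The element $\Delta(q,q')=s(q)s(q')s(qq')^{-1}$ is a product of at most six conjugates of relators $\rho_n^{\pm1}$, $n\in S$.*

**(N3)** *Let $e\in E=E_{m,r}$ and $S'=\{n\equiv r\ (\mathrm{mod}\ m):\alpha n\in S\}$. Then $s_{S'}(e)\in E$ and $s_S(\sigma_\alpha e)=\sigma_\alpha s_{S'}(e)$. Also, $e\,s_{S'}(e)^{-1}$ is a product of $E$-conjugates of $\rho_n^{\pm1}$ with $n\in S'$ and $n\le|e|$.*

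*Proof.* **Uniqueness.** The geodesic of a normal pair projects to a local geodesic of $Y_S$. Indeed, at an $S$-apex, every other lift of the outgoing direction has coordinate at least $20$ away from the incoming one. So the projection is the unique geodesic between its endpoints. Admissibility then determines its lift at each $S$-apex.

**Existence and (N1).** Suppose that $(1,y)$ is normal, and put $y'=ya$. Let $v$ be bad for $(1,y')$. Then
$$0<|\varphi_v(y)-\varphi_v(y')|\le2,\qquad 20<|\varphi_v(1)-\varphi_v(y')|\le82 .$$
So $v$ is the point where $[1,y]$ and $[1,y']$ separate. In particular, it is the only bad apex.

Choose $y''=g_v^{\pm1}y'$ so that $v$ is not bad for $(1,y'')$. The new coordinate difference is at least $18$, so $[1,v]\cup[v,y'']$ is a geodesic. The coordinate pairs at its other apexes are unchanged. Thus $(1,y'')$ is normal, and existence follows by induction on word length. The assertions about inverses and letters follow from the definition.

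Lemma 4.2 gives the description of the reduced words, with $n$ the size of $v$. Since $[1,y]$ reaches height $n/2$ and projects to a geodesic, $n\le|q|_S$.

The image of $v$ in $Y_S$ is the point where the geodesics from $1$ to $q$ and to $qa$ separate. So $n$, and the three coordinates modulo $100$, do not depend on $\theta$. A move requires some $t$ between $\varphi_v(y)$ and $\varphi_v(y')$ with $t\equiv\theta_1$ or $t-\varphi_v(1)\equiv\pm\theta_2\pmod{100}$. That interval has length at most $2/n$, which gives the probability bound.

**(N2).** We show that if $(x,y)$ and $(y,z)$ are normal and $y$ is not a bad apex for $(x,z)$, then at most three replacements $z\mapsto g_v^jz$, with $|j|\le2$, make $(x,z)$ normal. This applies to $x=1$, $y=s(q)$, $z=s(q)s(q')$.

Let $v$ be bad for $(x,z)$. Then $\varphi_v(y)$ equals neither $\varphi_v(x)$ nor $\varphi_v(z)$, and is more than $10$ away from one of them. So $v$ is the point where $[x,z]$ separates from $[x,y]$, or the point where $[z,x]$ separates from $[z,y]$. There are thus at most two bad apexes.

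Since $|\varphi_v(x)-\varphi_v(z)|\le160$, a rotation $g_v^j$ with $|j|\le2$ corrects $v$. If the new coordinate difference is at least $2$, the rotated path is a geodesic with one bad apex fewer. Otherwise the original difference exceeded $98$. Then $\varphi_v(y)$ was more than $18$ away from both coordinates, and $v$ lay on all three sides of the triangle. So two rotations suffice if no bad apex lies on all three sides.

If a bad apex $v$ does lie on all three sides, correct it first, obtaining $z_1$. The triple $(x,v,z_1)$ satisfies our hypotheses. We have $\varphi_v(x)\ne\varphi_v(z_1)$. Otherwise $\varphi_v(x)$ and $\varphi_v(z)$ would be congruent and both admissible with $\varphi_v(y)$, hence equal. So $[v,x]\cap[v,z_1]=\{v\}$, and the previous case applies.

**(N3).** Put $S''=\{n:\alpha n\in S\}$, and compute $s_{S''}(e)$ one letter at a time. By (N1) and $(*)$, each move takes place in $\Sigma$ and has size congruent to $r$. So $s_{S''}(e)$ lies in $E$ and differs from $e$ by a product of the stated form. It is also normal for $S'\subseteq S''$, so it equals $s_{S'}(e)$.

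Extend $\sigma_\alpha$ to $Y$ by dilating each half-plane by $\alpha$. At vertices this map is an isomorphism on links. At other points, it maps the link onto the directions contained in one half-plane, or in two half-planes sharing a ray. These inclusions preserve link distances up to $\pi$. After rescaling, the map is therefore a local isometry, and hence an isometric embedding.

It sends apexes of size $n$ to apexes of size $\alpha n$, preserving coordinates. At any other apex, coordinates of image points differ by at most $2$. So it sends $S''$-normal pairs to $S$-normal pairs. ∎

**Corollary 4.4.** *In the notation of (N3), $|\sigma_\alpha e|_S=\alpha|e|_{S'}$. Moreover, $E\cap R_{S'}$ is the normal closure in $E$ of the $\rho_n$, $n\in S'$.*

*Proof.* The second assertion follows from (N3), which also shows that $\sigma_\alpha e\in R_S$ if and only if $e\in R_{S'}$. By Lemma 4.1, the two lengths are attained in $\sigma_\alpha E$ and in $E$, respectively. ∎

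## 5. A machine

A *machine* has finitely many states, including an initial state $p_0$, and finitely many *transitions* $(p,\alpha,p',\beta,m,r)$. Here $p\ne p'$ are states, $\alpha,\beta\ge1$, and $0\le r<m$. A *configuration* is a pair $(p,n)$ with $n\ge1$, and $n$ is its *size*. The transition joins $(p,\alpha n)$ to $(p',\beta n)$ by an undirected edge for every positive $n\equiv r\pmod m$. Let $\Gamma$ be the component of $(p_0,1)$, and put $S_p=\{n:(p,n)\in\Gamma\}$.

In addition, each state carries finitely many *variables*. Each transition carries finitely many homogeneous linear *equations*, with coefficients $0,\pm1$, in the variables of its two states. A variable $\xi$ of $p$ gives a *symbol* $\xi(n)$ for each $n\in S_p$. Let $Z$ be the abelian group generated by all symbols, subject to the equations along all edges of $\Gamma$.

**Proposition 5.1.** *Let $(Z_i,U_i,N_i)_{i\ge1}$ be a computable sequence of finite abelian groups $Z_i$, finite indexed generating families $U_i$, and integers $N_i\ge2$. There are a machine, positive integers $\ell_i$, and disjoint finite subgraphs $\Gamma_i\subset\Gamma$ carrying all symbols and equations, such that:*

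**(M1)** *The symbols and equations of $\Gamma_i$ present $Z_i$. Thus $Z=\bigoplus Z_i$.*

**(M2)** *Sizes in $\Gamma_i$ lie in $[\ell_i,\ell_{i+1})$, and $\ell_{i+1}>N_i^2\ell_i+\sum_{k\le i}|Z_k|\ell_k$.*

**(M3)** *The part of $\Gamma_i$ of size at most $N_i^2\ell_i$ is a disjoint union of paths, called* wires, *one for each $u\in U_i$. Each configuration on that wire carries one symbol, equal to $u$ in $Z_i$. Each edge of the wire carries one equation, identifying the symbols at its ends. Each wire contains a configuration of size less than $2\ell_i$.*

**(M4)** *Every configuration of $\Gamma$ of size $n\in[2\ell_i,N_i^2\ell_i]$ has a neighbour of size at most $n/2$. If the configuration is on a wire, so is this neighbour.*

*Proof.* The graph we construct is bipartite. We may therefore allow $p=p'$, and afterwards record the parity in the state. An equation at a single state can be imposed by a transition to a new dead-end state.

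Following Minsky, we store counters as exponents of primes in $n$. An increment, decrement or zero test is then a finite set of transitions. We use the following standard fact (Morita [M], after Bennett). A program can be effectively converted into a counter machine that is deterministic both forwards and backwards, that halts when the program does, and that ends with its input counters restored. Finitely many possible answers can be recorded in the halting state. No instruction enters the start state or leaves a halting state. Thus the component of a start configuration is just its computation path.

*Backbone.* We will choose a decidable set $\{h_1<h_2<\cdots\}$, where $h_i$ has $2$-adic valuation $i$. Give $p_0$ the transition $n\mapsto33\cdot137\,n$. Attach to $p_0$ a reversible machine that decides whether the exponent $h$ of $137$ is in this set. Its other counters use primes greater than $137$. Make each of its steps, including the attaching step, also multiply $n$ by a new prime so large that the size at least doubles. For $h=h_i$ it accepts at a size $g_i33^h137^h$, where all prime factors of $g_i$ exceed $137$. These states carry no variables.

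Everything attached beyond this accepting configuration will form $\Gamma_i$. Put $\ell_i=g_i66^{h_i}$.

*Grid.* Join the accepting state to a grid state, preserving $n$, under the test $\gcd(n,35)=1$. Give the grid state the transitions $3n\leftrightarrow5n$ and $11n\leftrightarrow7n$. We get a grid of configurations of sizes
$$n(x,y)=g_i\,137^h\,5^x3^{h-x}\,7^y11^{h-y},\qquad 0\le x,y\le h.$$
The grid state carries variables $\mathsf a,\mathsf b,\mathsf s$, with equations
$$\mathsf a(x,y+1)=\mathsf a(x,y),\qquad \mathsf s(x+1,y)=\mathsf s(x,y)+\mathsf b(x,y),\qquad \mathsf s(0,y)=\mathsf s(h,y)=0.$$

*Labels.* Compute a finite abelian presentation of $Z_i$, with generators $u_0,\dots,u_{k-1}$ beginning with $U_i$, and with relations $\sum_xc(x,y)u_x=0$ for $y=0,1,\dots$. By adding negatives and copies of generators, arrange that $c(x,y)\in\{0,1\}$. Extend $c$ by zero. We will take $h_i$ larger than $2k$ and the number of relations.

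Label $(x,y)$ with "$\mathsf b=\mathsf a$" if $c(x,y)=1$, and with "$\mathsf b=0$" otherwise. Add "$\mathsf a=0$" if $x\ge k$. Add "wire" if $x<|U_i|$ and $y$ is the largest integer with $(5/3)^x(7/11)^y\ge1$. This $y$ is at most $2x\le h$.

The label is a computable function of $(x,y,h)$ that does not depend on the choice of the $h_i$. Indeed, $i$ is read from $h$, and we use a default label if $h$ is odd or too small.

Attach to the grid state a reversible machine that computes the label from the counters $3,5,7,11$, using new primes for work. For each label, join the corresponding halting state to the same state in a separate copy of this machine. The path leaving a grid point runs through the computation, and then backwards through a copy of it. It ends at size $n(x,y)$, in a state that records the label. Copy $\mathsf a$ and $\mathsf b$ along this path, and impose the equations of the label at its end. This gives (M1).

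*Wires.* If the label contains "wire", join its end state, under the test that $n$ is odd, to a new state with the transition $137n\leftrightarrow2n$. Copy $\mathsf a$ along the resulting path. The path descends to a size in $[\ell_i,2\ell_i)$. All configurations of $\Gamma_i$ off these paths have size at least $g_i137^h>2^h\ell_i$. We require $2^{h_i}\ge N_i^2$, which gives (M3).

*The numbers $h_i$.* Choose $h_{i+1}$ satisfying the requirements above, and larger than all sizes in $\Gamma_i$ and than $N_i^2\ell_i+\sum_{k\le i}|Z_k|\ell_k$. This refers to the deciding machine itself, which Kleene's recursion theorem permits. On input $h$, the program generates $h_1,h_2,\dots$ until it reaches or passes $h$. To do so it simulates the deciding machine only on inputs $h_i<h$. By induction on $h$, it always halts.

This gives (M2). A configuration in the range of (M4) now lies on a wire or in the backbone, so (M4) holds. ∎

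## 6. The group

Fix a machine as in Proposition 5.1, and include the reverse of each transition.

Each state $p$ has two *control channels* $p^0,p^1$, and two channels $\xi^+,\xi^-$ for each of its variables $\xi$. Fix an integer $B>2$ larger than all multipliers $\alpha,\beta$. A *register* $\kappa$ is a pair consisting of a channel and a *block* $b\in\{1,\dots,B\}$. Put $S_\kappa=S_p$, where $p$ is the state of the channel. Define
$$\mathbf F=\prod_\kappa F,\qquad \mathbf R=\prod_\kappa R_{S_\kappa},\qquad \bar V=\mathbf F/\mathbf R.$$
Write $w^\kappa$ for the copy of $w$ in register $\kappa$, and $\mathbf F_b$ for the product of the factors in block $b$.

From now on a *relator* is a word $\rho_n^\kappa$ with $n\in S_\kappa$. Give it the value $0$ in a control channel, and the value $\pm\xi(n)$ in the channel $\xi^\pm$. By asphericity, this defines a conjugation-invariant epimorphism $z:\mathbf R\to Z$. So $V=\mathbf F/\ker z$ is a central extension of $\bar V$ by $Z$. The image of every $\mathbf F_b$ in $V$ contains $Z$.

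A *rule* $t$ consists of a subgroup $E_t=E_{m,r}$, a set $S_t$, and two lists of entries $(\kappa;\alpha)$. The registers within each list are distinct.

For each transition $(p,\alpha,p',\beta,m,r)$, take $E_t=E_{m,r}$ and $S_t=\{n\equiv r\ (\mathrm{mod}\ m):\alpha n\in S_p\}$. Put
$$P=\{(p^0,b;\alpha):b\le\beta\},\qquad P'=\{(p'^0,b;\beta):b\le\alpha\}.$$
Introduce the following rules.

- **(T1)** $P\to P'$.
- **(T2)** $P\to P'\cup\{(p'^1,1;\beta)\}$.
- **(T3)** For each equation of the transition, $M\to M\cup J$. Here $M=\{(p^0,1;\alpha),(p'^0,1;\beta)\}$. For each term $\pm\xi$ of the equation, $J$ contains $(\xi^\pm,1;\alpha)$ or $(\xi^\pm,1;\beta)$, according as $\xi$ belongs to $p$ or $p'$.

For each state $p$, introduce the following rules, with $E_t=F$, $S_t=S_p$, and all multipliers equal to $1$.

- **(S1)** $\{\kappa\}\to\{\kappa'\}$, for any two control registers of $p$.
- **(S2)** $M\to M\cup\{(\xi^+,b),(\xi^-,b')\}$, where $M=\{(p^0,b),(p^0,b')\}$, for each variable $\xi$ of $p$ and all $b,b'$, possibly equal.

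Every rule has four properties.

1. For each entry $(\kappa;\alpha)$, we have $\{n\equiv r\ (\mathrm{mod}\ m):\alpha n\in S_\kappa\}=S_t$.
2. For $n\in S_t$, the values $z(\rho^\kappa_{\alpha n})$ sum to zero over each list.
3. The two lists have the same *weight*, defined as the sum over blocks of the largest multiplier in that block.
4. Some block $b(t)$ occurs in neither list.

Put $\hat E_t=E_t\times\mathbf F_{b(t)}$. The two lists define homomorphisms $\lambda_t,\mu_t:\hat E_t\to\mathbf F$ by
$$(e,f)\longmapsto f\prod_{(\kappa;\alpha)}(\sigma_\alpha e)^\kappa .$$
By property 1 and Corollary 4.4, $\lambda_t^{-1}\mathbf R=\mu_t^{-1}\mathbf R$. By property 2 and the same corollary, $z\lambda_t=z\mu_t$ on this subgroup. Hence $\lambda_t(e)\mapsto\mu_t(e)$ is an isomorphism between subgroups of $V$. Both subgroups contain $Z$, and the isomorphism fixes $Z$ pointwise.

Define the multiple HNN extension
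$$G=\langle V,\ \text{all rules }t\mid t^{-1}\lambda_t(e)t=\mu_t(e),\ e\in\hat E_t\rangle .$$
Then $Z$ is central in $G$, and $\bar G=G/Z$ is the corresponding HNN extension of $\bar V$. We generate both groups by the letters of $\mathbf F$ and the stable letters.

**Proposition 6.1.** *$G$ is finitely presented.*

*Proof.* The argument is a variant of Higman's rope trick. Let $G^*$ have the same generators and the following finitely many relations: those of $\mathbf F$, the HNN relations for finite generating sets of the $\hat E_t$, and $\rho_1^{(p_0^0,1)}=1$. We must show that $\ker z$ is trivial in $G^*$.

All the *rule words*
$$t^{-1}\lambda_t(\rho_n)\,t\,\mu_t(\rho_n)^{-1},\qquad n\in S_t,$$
are trivial in $G^*$. By (S1), if one control relator at a configuration is trivial, then all are. By (T1) and (T2), this passes to neighbouring configurations. So all control relators are trivial.

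Now (S2) gives $\rho_n^{(\xi^+,b)}\rho_n^{(\xi^-,b')}=1$ for all $b,b'$. Thus the element $\rho_n^{(\xi^+,b)}$ does not depend on $b$. Every generator commutes with some entire block, so this element is central. By (T3), these central elements satisfy the defining relations of $Z$. Therefore $\mathbf R\to G^*$ factors through $z$. ∎

## 7. Loops in $\bar G$

In this section "null" refers to $\bar G$, and constants in $O(\cdot)$ depend only on the machine.

By Britton's lemma, a word representing an element of $\bar V$ has a *parse tree*. Its nodes are subwords representing elements of $\bar V$. A leaf is empty or a letter of $\mathbf F$. A binary node is the concatenation of its two nonempty children. A unary node is $t^{\mp1}w't^{\pm1}$, where the child $w'$ represents an element of the appropriate associated subgroup.

Give $\bar V$ the norm
$$\|v\|=\sum_b\ \max_{\kappa\text{ in block }b}|v_\kappa|_{S_\kappa}.$$
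By Corollary 4.4 and properties 1, 3 and 4, the HNN isomorphisms preserve this norm. Induction on the parse tree gives $\|v\|\le|w|$ for every word $w$ representing $v$. Thus **$\bar V$ is undistorted in $\bar G$.**

Define normal forms in $\bar V$ and in $\hat E_t$ coordinatewise, using the same $\theta$ everywhere, and using $S_t$ on the factor $E_t$. By (N3),
$$s(\lambda_te)=\lambda_t\,s(e),\qquad s(\mu_te)=\mu_t\,s(e).\tag{1}$$

For $v\in\bar V$ and $\tau\in[0,1]$, let $v[\tau]\in\bar V$ be represented, in each register, by the prefix of $s(v_\kappa)$ of length $\lfloor\tau|s(v_\kappa)|\rfloor$. By (N1), for a letter $a$ of $\mathbf F$, both
$$\sup_\tau d\big(v[\tau],(va)[\tau]\big)\quad\text{and}\quad\big||s(va)|-|s(v)|\big|$$
are $O(n)$ if there is a move of size $n$, and $O(1)$ otherwise. So their expectations are $O(1)$. By inversion, the same holds for $\sup_\tau d(a\cdot v[\tau],(av)[\tau])$.

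Suppose that $v$ lies in the domain of a rule $t$. Every prefix of a reduced word of $E_t$ is within bounded distance of $E_t$. So (1) gives $d(t^{-1}v[\tau],(t^{-1}vt)[\tau])=O(1)$, and similarly for $t^{-1}$.

Adding these estimates along a branch of the parse tree gives the following. If a node $xwy$ represents $v'$ and its descendant $w$ represents $v$, then
$$\mathbb E\,\sup_\tau d\big(x\cdot v[\tau],\,v'[\tau]\big)=O(|x|+|y|),\qquad \mathbb E\,|s(v)|=O(|w|).\tag{2}$$

**Proposition 7.1 (division).** *For every $\varepsilon>0$ there is $K$ with the following property. If $K\ell_i\le L\le N_i^2\ell_i/K$, then $A_{\varepsilon L}(w)\le K$ in $\bar G$ for every null word $w$ of length at most $L$.*

*Proof.* Call a class of null words *divisible* if the statement holds for that class. Changing $\varepsilon$ and $K$ then allows words of length at most any fixed multiple of $L$. Below, $\eta$ is a sufficiently small constant multiple of $\varepsilon$, and $K$ is large enough that $\eta L\ge2$.

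We use two elementary operations.

- *Sorting.* A word of length $O(L)$ in the letters of $\mathbf F$ can be sorted by registers using $O(\eta^{-2})$ loops of length $O(\eta L)$. Cut it into $O(1/\eta)$ pieces, sort each piece, and commute the resulting subwords.
- *Ladders.* Two paths of length $O(L)$ that fellow travel at distance $O(\eta L)$ bound $O(1/\eta)$ loops of length $O(\eta L)$.

**Relators.** First, rule words are divisible. Write $\rho_n$ as a product of $O(1/\eta)$ elements of $E_t$ of length $O(\eta L)$, apply the HNN relation to each, and sort.

Now take a relator of size $n\in[2\ell_i,N_i^2\ell_i]$. Read the proof of Proposition 6.1 along the single edge given by (M4), using (M3) if the relator carries a symbol. This expresses the relator as a product of $O(1)$ conjugates of rule words of length $O(n)$, relators of size at most $n/2$, and their inverses. After $O(1+|\log\varepsilon|)$ iterations, the remaining relators have length at most $\varepsilon L$. So relators are divisible.

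**Words without stable letters.** By sorting, we may assume that $w$ lies in one register. Compute the normal forms of its prefixes $w_j$ successively. By (N1), we can choose $\theta$ so that the moves have total size at most $2L$. Then every $s(w_j)$ has length $O(L)$.

Give each step the cost $1$, plus the size of its move if there is one. Group the steps into $O(1/\eta)$ intervals, each of which is a single step or has total cost at most $\eta L$. Then $w$ is freely the product, over these intervals $[j,j']$, of the words
$$s(w_j)\,(w_j^{-1}w_{j'})\,s(w_{j'})^{-1}.$$
For a single step, this word is trivial or conjugate to a relator or its inverse, of size at most $L$. For the other intervals it bounds a ladder. So these words $w$ are divisible.

**General words.** Assume that $|w|>\eta L$. The nodes of length greater than $\eta L$ form a subtree of the parse tree with at most $1/\eta$ leaves. These leaves have length at most $2\eta L$. Along an unbranched chain of the subtree, each step changes the length by at most $\eta L$. The total change along all such chains is at most $L$.

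We can therefore mark $O(1/\eta)$ nodes of the subtree, including its root, leaves, branch nodes and their children, so that consecutive marked nodes along a chain differ in length by at most $2\eta L$. For each marked node $u$, choose a word $\hat u$ without stable letters, of length $O(|u|)$, that represents the same element. At the root choose the empty word. Then $w$ is a product of $O(1/\eta)$ conjugates of words of three kinds:

- $u\hat u^{-1}$ at a leaf of the subtree;
- $\hat u_1\hat u_2\hat u^{-1}$ at a branch node $u=u_1u_2$;
- $x\hat u_1y\hat u^{-1}$ for consecutive marked nodes $u=xu_1y$ along a chain.

Words of the first kind have length $O(\eta L)$. Words of the second kind were treated above.

For the third kind, apply (2) and Markov's inequality. They give a $\theta$ for which the two normal-form paths have length $O(L)$ and fellow travel at distance $O(\eta L)$. The word then splits into a ladder and two null words of length $O(L)$ without stable letters. ∎

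The next proposition measures the central element that a null word represents in $G$.

**Proposition 7.2 (central estimate).** *There is a constant $c_0$ with the following property. Fix $i$, and call a word* short *if its length is at most $N_i^2\ell_i/c_0$. To each short null word $w$ one can assign $\zeta(w)\in\mathbb Z^{U_i}$ so that:*

**(a)** *If $w$ is freely equal to a short word $\prod g_aw_ag_a^{-1}$ with all $w_a$ null, then $\zeta(w)=\sum\zeta(w_a)$.*

**(b)** *If $\xi(n)$ lies on the wire $u$ and $\rho_n^{(\xi^+,b)}$ is short, then $\zeta(\rho_n^{(\xi^+,b)})$ is the basis element $u$.*

**(c)** *$\ell_i\|\zeta(w)\|_1\le c_0|w|$.*

**(d)** *In $G$, the word $w$ represents an element of $Z_1\oplus\dots\oplus Z_i$ whose last component is the image of $\zeta(w)$.*

*Proof.* Put $L=N_i^2\ell_i/c_0$. Define a conjugation-invariant homomorphism $\tilde z:\mathbf R\to\mathbb Z^{U_i}$ as follows. Send $\rho_n^{(\xi^\pm,b)}$ to $\pm u$ if $\xi(n)$ lies on the wire $u$ of $\Gamma_i$. Send all other relators to $0$.

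If $c_0$ is large, (M3) shows that $\tilde z\lambda_t(\rho_n)=\tilde z\mu_t(\rho_n)$ for all $n\in S_t$ with $n=O(L)$. By (N3),
$$\tilde z\lambda_t\ \text{ and }\ \tilde z\mu_t\ \text{ agree on }\ e\,s(e)^{-1}\ \text{ for }e\in\hat E_t\text{ with }|e|=O(L).\tag{3}$$

We construct a $\mathbb Z^{U_i}$-valued $1$-cochain $\psi$ on part of the Cayley graph of $\bar G$. On each coset of $\bar V$, choose $\psi$ so that its integral around any loop labelled by $w\in\mathbf R$ is $\tilde z(w)$.

Next consider $t$-edges in the ball of radius $L$. Call two of them parallel if they are opposite sides of a quadrilateral labelled $t^{-1}\lambda_t(e)t\mu_t(e)^{-1}$. Since $\bar V$ is undistorted, Lemma 4.1 and Corollary 4.4 let us take $|e|=O(L)$. In each parallelism class, set $\psi=0$ on one edge. Join every other edge of the class to it by one such quadrilateral, and define $\psi$ on that edge so that the integral around the quadrilateral vanishes.

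Now take any quadrilateral with both $t$-edges in the ball and $|e|=O(L)$. Compare it with the two chosen quadrilaterals. Its integral is $\pm(\tilde z\lambda_t(e')-\tilde z\mu_t(e'))$ for some $e'$ of length $O(L)$ with $s(e')=1$. This is zero by (3). Again by (3), the integral remains zero when $e$ is replaced by $s(e)$.

Let $\zeta(w)$ be the integral of $\psi$ around the loop labelled $w$ at the identity. Fix $\theta$, and join the endpoints of each node of a parse tree by the normal form. By (1), unary nodes give quadrilaterals with integral zero. Hence
$$\zeta(w)=\sum_{\text{binary nodes}}\tilde z\big(\Delta(v_1,v_2)\big),\tag{4}$$
where $v_1,v_2$ are the elements represented by the two children, and $\Delta$ is taken coordinatewise. The same formula holds for any translate of the loop inside the ball. This proves (a), and (b) holds by construction.

By (1), formula (4) with $z$ in place of $\tilde z$ computes the element that $w$ represents in $G$. By (N1), each $\Delta(v_1,v_2)$ lies in the normal closure of the relators whose size is at most the length of the node. Together with (M2) and (M3), this gives (d).

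For (c), consider a binary node whose children have lengths $a\le b$. Relators of size less than $\ell_i$ have $\tilde z=0$. So its term in (4) satisfies three bounds:

- it vanishes if $a+b<\ell_i$;
- its norm is $O(1)$, by (N2);
- its expected norm is $O(a/\ell_i)$.

For the last bound, work in one register, and write the element of the shorter child as a word of length at most $a$. Multiply by it one letter at a time, once starting from the other child and once from the identity. The term is the difference of the total values of the moves in these two computations. By (N1), each step has a move of nonzero value with probability at most $2/\ell_i$.

There are at most $|w|/\ell_i$ nodes with $a\ge\ell_i$. For the nodes with $a<\ell_i\le a+b$, the shorter children are disjoint subwords, so their lengths sum to at most $|w|$. The left side of (4) does not depend on $\theta$. Taking expectations of norms proves (c), after increasing $c_0$ if necessary. ∎

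## 8. Proof of Theorem B

**The input to the machine.** Enumerate all pairs $(D,N)$, where $D$ is a finite abelian group with an integer-valued norm and $N\ge2$. For the $i$th pair, let $M=\max(1,\max_{x\in D}|x|)$, and give $D^{MN}$ the $\ell^1$ norm $|\cdot|_1$. Put
$$Z_i=D^{MN}/\text{diagonal},\qquad U_i=\{f\in D^{MN}:|f|_1\le M\},\qquad N_i=N.$$
We regard $U_i$ as an indexed generating family of $Z_i$. Let $G$ be the finitely presented group that §§5–6 produce from these data.

Compose $\zeta$ with the natural map $\mathbb Z^{U_i}\to D^{MN}$, and keep the name $\zeta$. Writing $\ell=\ell_i$, we have
$$|\zeta(w)|_1\le c_0M|w|/\ell.\tag{5}$$
Conversely, grouping coordinates greedily writes any $f\in D^{MN}$ as a sum of at most $2|f|_1/M+1$ elements of $U_i$. By (M3) there is a corresponding product $W_f$ of wire relators with
$$|W_f|=O(\ell|f|_1/M+\ell).\tag{6}$$
It represents the image of $f$ in $Z_i$, and $\zeta(W_f)=f$ if $W_f$ is short. By (M2) and (M3), all elements of $Z_1\oplus\dots\oplus Z_{i-1}$ have length $O(\ell)$ in $G$.

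**The scales.** Let $C$ be a countable abelian group. Give it an integer-valued norm with finite balls $B_j$, for example the word norm in which the $k$th element of an enumeration has weight $k$.

By residual finiteness, $\langle B_j\rangle$ has a finite quotient $D_j$ into which $B_{3j}\cap\langle B_j\rangle$ injects. Give $D_j$ the quotient norm. Its ball of radius $j$ is then identified with $B_j$, compatibly with norms and with all relations $a+b=c$ inside the ball.

For $j\ge2$, let $i(j)$ be the index of the pair $(D_j,j)$, and put
$$d_j=j\,\ell_{i(j)}.$$
We often suppress $j$, writing $d=N\ell$. Since $N\to\infty$, we have $\ell=o(d)$, and words of length $O(d)$ are eventually short. Fix any non-principal $\omega$, and use the notation of §2 for $X=\operatorname{Con}^\omega(G,(d_j))$.

**An epimorphism $\chi:\mathcal R\to C$.** Let $w\in\mathcal R$. By Proposition 7.2(d), $\zeta(w_j)$ is a diagonal element $(x_j,\dots,x_j)$. By (5),
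$$|x_j|\le c_0|w_j|/d_j.$$
So the $x_j$ are identified with elements of a fixed finite ball of $C$. Let $\chi(w)$ be their value for almost all $j$.

By Proposition 7.2(a), $\chi$ is a homomorphism, invariant under conjugation by $\mathcal F$. It vanishes on $\mathcal R_\varepsilon$ for $\varepsilon<1/c_0$, since nonzero norms are at least $1$. It is onto: if $f$ is the diagonal element given by $x\in C$, then $W_f$ is null in $G$ and has length $O(|x|d+\ell)$.

**Claim.** *For every $\varepsilon>0$ there is $K'$ such that, for all $r>0$ and all $w\in\ker\chi$ with $|w_j|\le rd_j$, we have $A_{\varepsilon rd_j}(w_j)\le K'$ in $G$ for almost all $j$.*

*Proof.* Put $L=rd$, and let $\eta$ be a sufficiently small constant multiple of $\varepsilon$. For large $j$, Proposition 7.1 gives a free equality
$$w=\prod_{a=1}^Kg_aw_ag_a^{-1},\qquad |w_a|\le\eta L,\quad |g_a|\le(K+1)L.$$
Here each $w_a$ is null in $\bar G$, and $K$ depends only on $\eta$. Put $f_a=\zeta(w_a)$ and $\Lambda=c_0M\eta L/\ell$. For almost all $j$ we have $\sum f_a=0$ and $|f_a|_1\le\Lambda$.

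We now reduce $w$ to the empty word using loops of $G$ of length $O(\eta L+K\ell)$. The number of loops will be bounded in terms of $K$ and $\eta$.

Each $w_a$ is central in $G$. Commute it past pieces of $g_a$ of length about $\eta L$ to remove the conjugators. Next replace $w_a$ by $W_{f_a}y_a$, where $y_a$ has length $O(\ell)$ and represents an element of $Z_1\oplus\dots\oplus Z_{i-1}$. Commute the $y_a$ to the end. Their product is null and has length $O(K\ell)$, so we can delete it. We are left with $\prod W_{f_a}$.

Give coordinate $k$ the mass $\sum_a|f_a(k)|$. Each coordinate has mass at most $KM$, and the total mass is at most $K\Lambda$. So the coordinates can be partitioned into at most $K+1$ sets $I_b$, each of mass at most $\Lambda+KM$. Let $f_{ab}$ agree with $f_a$ on $I_b$ and vanish elsewhere.

Replace each $W_{f_a}$ by $\prod_bW_{f_{ab}}$. Commute these central factors to obtain
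$$\prod_b\Big(\prod_aW_{f_{ab}}\Big).$$
Each bracket is null, because $\sum_af_{ab}=0$. By (6), the brackets and all the loops used have length $O(\eta L+K\ell)$. Since $\ell=o(L)$, this is eventually at most $\varepsilon L$. ∎

The Claim shows that $\ker\chi=\mathcal R_\varepsilon$ for all $\varepsilon<1/c_0$. It also verifies the hypothesis of Lemma 2.2, because $\chi(w)=0$ whenever $|w_j|\le d_j/(2c_0)$. Thus all sufficiently small loops in $X$ are null-homotopic. For small $\varepsilon$, Lemma 2.1 gives
$$\pi_1X\cong\mathcal R/\mathcal R_\varepsilon=\mathcal R/\ker\chi\cong C.$$
This proves Theorem B. ∎
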